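\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\def\Z{\mathbf{Z}}
\def\R{\mathbf{R}}
\def\P{\mathbf{P}}

\begin{document}

\title[Colourings with no symmetric progression]{Colourings with no symmetric four-term progression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A \emph{progression} is a quadruple $x, x+d, x+2d, x+3d$ with $d \neq 0$. It is \emph{symmetric} for a given colouring if its two outer terms share a colour and its two inner terms share a colour. We colour $[N]$ with $\exp(O((\log N)^{3/4}(\log\log N)^{1/2}))$ colours so that no progression is symmetric, and indeed so that every progression receives at least three colours. It follows that there are Fourier-uniform subsets of $\Z/p\Z$ of density $\alpha$ in which the density of progressions is at most $\exp(-(\log \frac{1}{\alpha})^{4/3 - o(1)})$. This answers a question of Deng, Tidor and Zhao and a question of Ruzsa.
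\end{abstract}
\maketitle

Fix integers $q \geq 2$ and $n \geq 4$, and a real number $\lambda$ with $1 \leq \lambda \leq n/4$. These will be chosen in terms of $N$ later. Let $Y := \{0,\dots,q^n - 1\}$, and for $y \in Y$ let $\pi(y) \in \{0,\dots,q-1\}^n$ be the string of base $q$ digits of $y$. Put
\[ J := \lceil \log_2 (q\sqrt{n}) \rceil, \qquad \mu := \lambda e^{\sqrt{72 \lambda n}}, \qquad K := \lceil \mu^2 e^{\lambda} \rceil. \]
We first construct a random set $E \subset Y$ and a random colouring $\chi$ of $Y$, from a fixed palette of $3^n K^J$ colours, such that
\begin{equation}\label{rare} \P(y \in E) \leq 3J e^{-\lambda} \quad \text{for each } y \in Y, \end{equation}
and such that, for every outcome,
\begin{equation}\label{trap} y, y' \in Y \setminus E, \quad y \neq y', \quad \chi(y) = \chi(y') \quad \Longrightarrow \quad \tfrac{1}{3}(2y + y') \in E. \end{equation}

For each scale $\rho \in \{2, 4, \dots, 2^J\}$, set $R := \rho \sqrt{n/(72\lambda)}$. Take a Poisson process of \emph{centres} in $\R^n$, with intensity such that a ball of radius $R$ contains $\lambda$ centres on average, and give each centre an independent uniform \emph{label} in $[K]$. Call $u \in \R^n$ \emph{exceptional at scale $\rho$} if at least one of the following holds:
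\begin{enumerate}
\item[(a)] no centre is within distance $R$ of $u$;
\item[(b)] some centre $z$ satisfies $\Vert u - z \Vert_2^2 \leq R^2 - \rho^2/18$;
\item[(c)] two distinct centres within distance $R + \rho$ of $u$ have the same label.
\end{enumerate}
For fixed $u$, event (a) has probability $e^{-\lambda}$. Since $R^2 - \rho^2/18 = R^2(1 - 4\lambda/n)$, event (b) has probability at most $\lambda (1 - 4\lambda/n)^{n/2} \leq \lambda e^{-2\lambda} \leq e^{-\lambda}$. The ball in (c) contains on average $\lambda(1 + \rho/R)^n \leq \mu$ centres, hence on average at most $\mu^2/2$ pairs of centres, and so (c) has probability at most $\mu^2/(2K) \leq e^{-\lambda}$.

If $u$ is not exceptional at scale $\rho$, let $\chi_\rho(u)$ be the label of a nearest centre to $u$. Otherwise put $\chi_\rho(u) := 1$. Define $E$ to be the set of $y \in Y$ for which $\pi(y)$ is exceptional at one or more of the $J$ scales. Define $\chi(y)$ to be the list consisting of the vector $\pi(y) \bmod 3$ and the $J$ labels $\chi_\rho(\pi(y))$. Then \eqref{rare} follows from the union bound.

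To check \eqref{trap}, write $u := \pi(y)$, $v := \pi(y')$ and $w := \frac{1}{3}(2u + v)$. As $u \equiv v \pmod 3$, the entries of $w$ are integers, and they lie between $0$ and $q - 1$. Thus $\frac{1}{3}(2y + y')$ belongs to $Y$ and its digit string is $w$. Since $1 \leq \Vert u - v \Vert_2 \leq 2^J$, one of our scales satisfies $\rho/2 \leq \Vert u - v \Vert_2 \leq \rho$, and we work at this scale. Neither $u$ nor $v$ satisfies (a), so the centres defining $\chi_\rho(u)$ and $\chi_\rho(v)$ are within distance $R$ of $u$ and $v$ respectively. Both are therefore within distance $R + \rho$ of $u$. They have the same label and $u$ does not satisfy (c), so they are the same centre $z$. The weighted parallelogram law now gives
\[ \Vert w - z \Vert_2^2 = \tfrac{2}{3} \Vert u - z \Vert_2^2 + \tfrac{1}{3} \Vert v - z \Vert_2^2 - \tfrac{2}{9} \Vert u - v \Vert_2^2 \leq R^2 - \rho^2/18. \]
Hence $w$ satisfies (b), which proves \eqref{trap}. \vspace*{7pt}

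We can now colour $[N]$. Let $m$ be even, and let $p_1,\dots,p_m$ be distinct primes in $(3, q^n]$. Assume that
\begin{equation}\label{assume} 6mJ \leq e^{\lambda}, \quad \text{and any $m/2$ of the $p_i$ have product at least $N$.} \end{equation}
Write $r_i(x) \in \{0,\dots,p_i - 1\} \subset Y$ for the remainder of $x$ modulo $p_i$. Take $M := \lfloor \log_2 N \rfloor + 1$ independent samples $(E_1,\chi_1),\dots,(E_M,\chi_M)$ of the pair $(E,\chi)$, and for $x \in [N]$ and $s \in [M]$ set
\[ H_s(x) := \{ i \in [m] : r_i(x) \in E_s \}. \]
By \eqref{rare} and \eqref{assume}, $H_s(x)$ is empty with probability at least $\frac{1}{2}$. Since $N 2^{-M} < 1$, we may fix the samples so that for every $x \in [N]$ there is an index $s(x)$ with
\begin{equation}\label{clean} H_{s(x)}(x) = \emptyset. \end{equation}

Let $t := \lfloor \log_2 M \rfloor + 1$. A sequence of $t$ independent uniform elements of $[m]$ misses a given set of size at least $m/2$ with probability at most $2^{-t} < 1/M$. For each $x \in [N]$ we may therefore choose a sequence $T(x) \in [m]^t$ such that
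\begin{equation}\label{hit} T(x) \text{ has a term in } H_s(x) \text{ for every $s \in [M]$ with } \# H_s(x) \geq m/2. \end{equation}
The colour of $x$ is defined to be
\[ c(x) := \Big( s(x),\ \big(\chi_{s(x)}(r_i(x))\big)_{i \in [m]},\ T(x),\ \big(r_i(x)\big)_{i \in T(x)} \Big). \]

We claim that no progression in $[N]$ is symmetric for $c$. Let $x, x+d, x+2d, x+3d$ be a progression with $c(x) = c(x+3d)$, and write $s := s(x) = s(x+3d)$. The main point is that
\begin{equation}\label{detect} H_s(x + d) = \{ i \in [m] : p_i \nmid d \}. \end{equation}
If $p_i \mid d$ then $r_i(x+d) = r_i(x)$, and this lies outside $E_s$ by \eqref{clean}. If $p_i \nmid d$ then $y := r_i(x)$ and $y' := r_i(x+3d)$ are distinct. They lie outside $E_s$ by \eqref{clean}, and $\chi_s(y) = \chi_s(y')$ because $c(x) = c(x+3d)$. By \eqref{trap}, $\frac{1}{3}(2y + y')$ is an element of $E_s$. This integer lies between $0$ and $p_i - 1$ and is congruent to $x + d$ modulo $p_i$, so it is $r_i(x+d)$. This proves \eqref{detect}.

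Now $0 < |d| < N$, so by \eqref{assume} fewer than $m/2$ of the $p_i$ divide $d$. By \eqref{hit} and \eqref{detect}, some term $i$ of $T(x+d)$ has $p_i \nmid d$. If we had $c(x+d) = c(x+2d)$, then $r_i(x+d)$ and $r_i(x+2d)$ would be equal, that is to say $p_i \mid d$. So the inner terms have different colours, and the claim follows.

The number of colours used by $c$ is at most $M (3^n K^J)^m (m q^n)^t$. For large $N$ put $L := \log N$, and take
\[ \lambda := \log L, \qquad n := \lceil L^{1/2} \rceil, \qquad q := \lceil \exp(L^{1/4} \lambda^{-1/2}) \rceil, \qquad m := 2 \Big\lceil \frac{L}{\log (q^n/2)} \Big\rceil. \]
Then $\log (q^n) = (1 + o(1)) L^{3/4} \lambda^{-1/2}$, and
\[ m = O(L^{1/4} \lambda^{1/2}), \quad J = O(L^{1/4} \lambda^{-1/2}), \quad \log K = O(L^{1/4} \lambda^{1/2}), \quad t = O(\lambda). \]
By Chebyshev's estimates we may choose all the $p_i$ in $(q^n/2, q^n]$, so that any $m/2$ of them have product at least $N$. Also $mJ = O(L^{1/2})$ whereas $e^{\lambda} = L$, so \eqref{assume} holds. Each of $\log M$, $mn$, $mJ \log K$ and $t \log (m q^n)$ is $O(L^{3/4}\lambda^{1/2})$. We conclude that \emph{$[N]$ has a colouring with no symmetric progression in which the number of colours is at most}
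\begin{equation}\label{main} \exp \big( O( (\log N)^{3/4} (\log \log N)^{1/2} ) \big). \end{equation}
\vspace*{0pt}

A second, cheaper colouring deals with the other two-coloured progressions. Keep the same $n$, let $b := \lfloor N^{1/n} \rfloor + 1$, and write $\pi'(x) \in \{0,\dots,b-1\}^n$ for the base $b$ digits of $x \in [N]$. The \emph{type} of a digit $a$ is the triple
\[ \big( a \bmod 6,\ \lfloor \log_{3/2} (a+1) \rfloor,\ \lfloor \log_{3/2} (b - a) \rfloor \big). \]
If $a \leq a'$ have the same type then $2(a' - a)$ is less than both $a + 1$ and $b - a'$. Hence every integer within distance $2(a' - a)$ of $[a,a']$ lies in $\{0,\dots,b-1\}$. Let $c'(x)$ record $\Vert \pi'(x) \Vert_2^2$ and the type of each digit of $x$. This takes at most $nb^2 (O(\log^2 b))^n = \exp(O(L^{1/2} \log L))$ values, so the product colouring $(c,c')$ still obeys the bound \eqref{main}.

Consider a progression in $[N]$ with $c'(x + id) = c'(x + jd)$ for some $0 \leq i < j \leq 3$. Since $j - i$ divides $6$, the nonzero vector $v := (\pi'(x + jd) - \pi'(x + id))/(j-i)$ has integer entries. For $0 \leq k \leq 3$ the entries of $\pi'(x + id) + (k - i)v$ lie in $\{0,\dots,b-1\}$, by the observation just made, and so this vector is $\pi'(x + kd)$. It follows that $\Vert \pi'(x + kd) \Vert_2^2$ is a quadratic polynomial in $k$ with leading coefficient $\Vert v \Vert_2^2 > 0$. Consequently, all pairs of indices at which $c'$ agrees have the same sum.

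A progression with at most two colours under $(c,c')$ has two distinct pairs of indices at which the colours agree. The only distinct pairs in $\{0,1,2,3\}$ with equal sums are $\{0,3\}$ and $\{1,2\}$, so such a progression would be symmetric for $c$. Therefore \emph{every progression in $[N]$ receives at least three colours under $(c,c')$.} \vspace*{7pt}

We turn to uniform sets. We will show that \emph{there is an absolute constant $\kappa > 0$ such that, for all sufficiently small $\alpha > 0$ and all odd primes $p$, some set $A \subset \Z/p\Z$ satisfies}
\begin{equation}\label{uniform} \max_{\xi \in \Z/p\Z} \Big| \frac{1}{p} \sum_{x \in \Z/p\Z} (1_A(x) - \alpha) e^{-2\pi i \xi x/p} \Big| = O_{\alpha}(p^{-1/2} \log^2 p) \end{equation}
\emph{and contains at most}
\begin{equation}\label{few} p^2 \exp \big( - \kappa (\log \tfrac{1}{\alpha})^{4/3} (\log \log \tfrac{1}{\alpha})^{-2/3} \big) \end{equation}
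\emph{progressions.} The case $\xi = 0$ of \eqref{uniform} shows that $A$ has density $\alpha + o(1)$ as $p \rightarrow \infty$.

Take $N := \lceil \exp( \kappa (\log \frac{1}{\alpha})^{4/3} (\log \log \frac{1}{\alpha})^{-2/3} ) \rceil$. If $\kappa$ is small enough then, by \eqref{main}, the colouring $c$ of $[N]$ uses at most $\alpha^{-1/5}$ colours. Colour $\theta \in [0,1)$ by
\[ \Phi(\theta) := \big( \lfloor 4\theta \rfloor,\ \lfloor N\theta \rfloor \bmod 3,\ c(\lfloor N\theta \rfloor + 1) \big). \]
Suppose that $\theta_0,\dots,\theta_3 \in [0,1)$ are in arithmetic progression modulo $1$, and put $\phi := \theta_2 - \theta_1$. We claim that
\begin{equation}\label{torus} \Phi(\theta_0) = \Phi(\theta_3), \quad \Phi(\theta_1) = \Phi(\theta_2) \quad \Longrightarrow \quad |\phi| < 1/(3N). \end{equation}
Indeed, the first component of $\Phi$ gives $|\theta_3 - \theta_0| < \frac{1}{4}$ and $|3\phi| < \frac{3}{4}$. The numbers $\theta_3 - \theta_0$ and $3\phi$ are congruent modulo $1$, so they are equal, and hence $\theta_j = \theta_0 + j\phi$ in $\R$ for each $j$. Write $n_j := \lfloor N \theta_j \rfloor$. The second component gives $n_0 \equiv n_3 \pmod 3$, from which $n_1 = \frac{1}{3}(2n_0 + n_3)$ and $n_2 = \frac{1}{3}(n_0 + 2n_3)$. If $n_0 \neq n_3$ then the numbers $n_j + 1$ would form a symmetric progression for $c$. Thus $n_0 = n_3$, and \eqref{torus} follows.

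Assign to each colour $a$ of $\Phi$ an independent uniform point $\sigma_a \in \R/\Z$. The only nonempty proper subsets of $\{1,-3,3,-1\}$ with sum zero are $\{1,-1\}$ and $\{-3,3\}$. Therefore $\sigma_{a_0} - 3\sigma_{a_1} + 3\sigma_{a_2} - \sigma_{a_3}$ is uniformly distributed unless $a_0 = a_3$ and $a_1 = a_2$. There are at most $12\alpha^{-1/5}$ colours, and $8\alpha (12 \alpha^{-1/5})^4 < 1$ for small $\alpha$. We may thus fix the $\sigma_a$ so that
\begin{equation}\label{generic} \Vert \sigma_{a_0} - 3\sigma_{a_1} + 3\sigma_{a_2} - \sigma_{a_3} \Vert_{\R/\Z} \leq 4\alpha \quad \Longrightarrow \quad a_0 = a_3, \ a_1 = a_2. \end{equation}
Identifying $\Z/p\Z$ with $\{0,\dots,p-1\}$, define
\[ A := \{ x \in \Z/p\Z : x^2/p \in \sigma_{\Phi(x/p)} + [0,\alpha) \pmod 1 \}. \]
Any progression $x_0,\dots,x_3$ in $\Z/p\Z$ has $x_0^2 - 3x_1^2 + 3x_2^2 - x_3^2 = 0$. If it lies in $A$, then the colours $a_j := \Phi(x_j/p)$ satisfy the hypothesis of \eqref{generic}, and so by \eqref{torus} its common difference $d$ satisfies $\Vert d/p \Vert_{\R/\Z} < 1/(3N)$. There are at most $p/N$ such nonzero $d$, which gives \eqref{few}.

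For \eqref{uniform}, note that $[0,1)$ splits into at most $N + 3$ intervals $I$ on each of which $\Phi$ is constant. Accordingly
\[ 1_A(x) - \alpha = \sum_I 1_I(x/p)\, g_I(x^2), \]
where $g_I + \alpha$ is the indicator function of an interval in $\Z/p\Z$ with $\alpha p + O(1)$ elements. Expand $1_I(\cdot/p)$ and $g_I$ in Fourier series on $\Z/p\Z$. In both cases the absolute values of the coefficients sum to $O(\log p)$, and the constant coefficient of $g_I$ is $O(1/p)$. The Gauss sum $\sum_x e^{2\pi i (hx^2 + kx)/p}$ has modulus $p^{1/2}$ whenever $p \nmid h$. Hence the left side of \eqref{uniform} is $O(N p^{-1/2} \log^2 p)$, and $N$ depends only on $\alpha$. \vspace*{7pt}

\emph{Remark.} Ruzsa asked whether a Fourier-uniform set of density $\alpha$ can have progression density below $\alpha^C$ for arbitrarily large $C$ (see \cite{croot-lev}). Gowers \cite{gowers} obtained $\alpha^{4 + \delta}$ for a small $\delta > 0$. Deng, Tidor and Zhao \cite{dtz} showed that a positive answer would follow if $N^{o(1)}$ colours suffice to avoid symmetric progressions in $[N]$, and asked whether they do. They achieved $O(N^{\log_{22} 3})$ colours, and the best earlier bound of which we are aware is $O(N^{1/4})$, due to Shi and Dong \cite{shi-dong}. The passage from $c$ to $A$ above is a version of the reduction in \cite{dtz}, included for completeness. That paper has a similar reduction for every even length $k \geq 4$. The colouring $c$ supplies its hypothesis too, since the middle four terms of a symmetrically coloured $k$-term progression are themselves symmetric.

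The problem of estimating the least number of colours for which every progression receives three is due to Erd\H{o}s \cite[Problem 160]{bloom}. It was already known that Behrend-type colourings \cite{behrend} such as $c'$ handle the non-symmetric patterns. In any colouring of the kind Erd\H{o}s asks for, no colour class contains a three-term arithmetic progression in $[N/2]$. The theorem of Kelley and Meka \cite{kelley-meka}, that subsets of $[N]$ without three-term progressions have density at most $\exp(-\Omega((\log N)^{1/12}))$, therefore shows that $\exp(\Omega((\log N)^{1/12}))$ colours are needed. So for this problem \eqref{main} has the right shape, though we do not know the true exponent.

Part of our argument resembles Green's construction of corner-free sets \cite{green}. There, confining digit sums to a window turns a congruence into an equation, after which the parallelogram law applies. The proof of \eqref{trap} takes two analogous steps at each scale, with labels in place of residues and the ball in (c) as the window. The idea that a spherical shell can hold almost all points, while the points between two distant members of it fall outside it, comes from Fox and Loh \cite{fox-loh} and Alon, Moitra and Sudakov \cite{ams}, who work at a single scale. Covering space by randomly placed balls is a standard device for partitioning metric spaces (see \cite{ccggp}). The step we believe to be new is the use of \eqref{clean}, \eqref{hit} and \eqref{detect}. The outer terms select a sample in which none of their residues is exceptional, so the exceptional residues of an inner term identify exactly the primes not dividing $d$. The inner term does not know which sample was selected, but it can afford to reveal enough residues to cover all of them.

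\end{document}
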